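\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\uu}{\mathfrak u}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\q}{\mathfrak q}
\newcommand{\dd}{\mathfrak d}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}

\begin{document}

\title{Holomorphic curves and embedded minimal surfaces\\ in symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The holomorphic curves that describe open Toda systems give, locally and with branch points, minimal surfaces in projective spaces and quadrics. We make this construction global and carry it over to symmetric spaces of compact type. Let $M$ be such a space, with no odd-dimensional sphere among its factors. If $\dim M\ge6$, then every compact Riemann surface of genus $g$ has a conformal minimal \emph{embedding} in $M$ that lies in no proper totally geodesic submanifold and has area at most $C_M(g+1)$. In dimensions four and five we obtain immersions. The condition on the factors is necessary, the growth of the area is optimal, and the embedding statement fails for $S^4$.
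\end{abstract}

\section{Introduction}

Fix a complex simple Lie algebra with simple roots $\alpha_k$, and let $h_k$ be the corresponding elements of its Cartan subalgebra. The solutions of the open Toda system
\begin{equation}\label{toda}
2\theta_{,z\bar z}=\sum_k h_k\,{\rm e}^{-2\alpha_k(\theta)}
\end{equation}
come locally from holomorphic curves in the flag manifold that are tangent to the distribution of simple root directions \cite{Pos,RS,SWX}. Doliwa \cite{Do} identified these curves for the four classical series and parametrized them by quadratures. Their Frenet frames give minimal surfaces in real, complex and quaternionic projective spaces and in quadrics. On a closed surface the quadratures have periods. The minimal surfaces may also have branch points and self-intersections.

\medskip\noindent
The local theory has since been extended to all compact Lie groups and symmetric spaces. Building on \cite{BR,Uh}, Burstall and Guest \cite{BG} gave Weierstrass formulae for harmonic maps of finite uniton number. Outer symmetric spaces were treated in \cite{EMQ,CP}.

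\medskip\noindent
The global results known to us concern particular targets. In Hermitian symmetric spaces one can use holomorphic curves. Bryant \cite{Br1} immersed every compact Riemann surface conformally and minimally in $S^4$, and Hano \cite{Ha} obtained linearly full immersions in $S^{2m}$. In $S^6$ the branched curves of \cite{Br2} were improved to embeddings by Rowland \cite{Ro}. Families of surfaces of higher genus in spheres are studied in \cite{CM} and, recently, in \cite{Ca}.

\medskip\noindent
Call a map into a symmetric space $M$ \emph{full} if its image lies in no connected totally geodesic submanifold of smaller dimension. We determine the spaces of compact type that admit full conformal minimal immersions of all compact Riemann surfaces. When $\dim M>2$, the only obstruction is an odd-dimensional sphere among the factors of $M$. When $\dim M\ge6$, the immersions can be taken to be embeddings, with area linear in the genus (Theorem \ref{main}). The result covers the spheres $S^{2m}$ with $m\ge3$, the spaces $\mathbb{HP}^n$ with $n\ge2$, all exceptional symmetric spaces, and all compact simple Lie groups of rank at least two.

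\medskip\noindent
We start from the rational curve of the principal $SL_2$, which corresponds to the reduction of (\ref{toda}) to the Liouville equation. We compose it with a meromorphic function and deform the result. Deforming a multiple cover by means of a vanishing first cohomology group is a standard device for curves without differential constraints \cite{Ko}. Here the constraint degenerates at the critical points of the cover. The main point is that this costs little if the cover has few \emph{distinct} critical points.

\medskip\noindent
Section 2 contains the Lie theory, and Section 3 recalls the twistor construction. The deformations are built in Section 4 and put in general position in Section 5. In each of these Sections the theorem is stated after its proof. Section 6 discusses sharpness and returns to the classical Toda systems.

\section{Involutions and graded Lie algebras}

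Let $M$ be a connected Riemannian symmetric space of compact type. Its \emph{factors} are the irreducible de Rham factors of its universal cover. Let $\uu$ be the Lie algebra of the isometry group, $\g=\uu\otimes\mathbb C$, and let $U\subset G$ be the adjoint groups.

The geodesic symmetry at a point acts on $\uu$ as an involution. Let $\tau$ be the involution of a base point and $\m$ its $(-1)$-eigenspace. Sending each point to its involution gives a covering
\[
M\longrightarrow M_0=\{u\tau u^{-1}:u\in U\}\subset U\tau\subset{\rm Aut}(\uu).
\]
This covering is a local isometry for a suitable bi-invariant metric on $U\cup U\tau$. The space $M_0$ is a component of the set of involutions in $U\tau$, so it is totally geodesic. It is the product of the corresponding spaces for the factors of $M$.

\medskip\noindent
Choose a $\tau$-stable maximal torus of $\uu$ and a $\tau$-stable positive system \cite[Ch.~VI]{Kn}. Let $\h$ be the complexified torus. Then $\tau$ permutes the simple roots by an involution $k\mapsto k'$. Take Chevalley generators $e_{\pm k}$ with $\bar e_k=-e_{-k}$, where the bar is conjugation with respect to $\uu$. After multiplying them by phases we have
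\[
\tau e_k=-e_{k'}\quad(k\ne k'),\qquad \tau e_k=\pm e_k\quad(k=k').
\]
Let $S$ be the set of $k$ for which the sign is minus. In particular $S$ contains every $k$ with $k\neq k'$. Define $\xi\in\h$ by $\alpha_k(\xi)=1$ for $k\in S$ and $\alpha_k(\xi)=0$ otherwise. Then
\[
\sigma=\exp(\pi i\ad\xi)\,\tau
\]
is the diagram automorphism $e_{\pm k}\mapsto e_{\pm k'}$, and $\sigma\xi=\xi$. The set $S$ meets the Dynkin diagram of every factor, because $\tau$ is nontrivial on each factor.

Let $\g_a$ be the $a$-eigenspace of $\ad\xi$. We say that its elements have \emph{degree} $a$. A superscript $\pm$ denotes an eigenspace of $\sigma$. Then
\[
\m\otimes\mathbb C=\bigoplus_a\m_a,\qquad
\m_a=\begin{cases}\g_a^+,&a\text{ odd},\\ \g_a^-,&a\text{ even}.\end{cases}
\]
Put
\[
\m_*=\m\cap\bigoplus_{a\ne0}\m_a,\qquad r=\dim_{\mathbb C}\bigoplus_{a>0}\m_a=\tfrac12\dim_{\mathbb R}\m_* .
\]

\medskip\noindent
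Suppose first that $M$ is irreducible. Then $\g^+$ is simple, with Chevalley generators proportional to $e_{\pm k}+e_{\pm k'}$. If $\sigma\ne1$, then $\g^-$ is an irreducible $\g^+$-module. (For these standard facts see \cite[Ch.~X]{He}.)

The generators of $\g^+$ have degrees $0$ and $\pm1$. Hence $\m_{1}=\g^+_{1}$ and $\m_{-1}=\g^+_{-1}$ generate a nonzero ideal of $\g^+$, that is, all of $\g^+$. It follows that $\m_*$ generates $\uu$ if $\sigma=1$ or $\m_2\ne0$.

If $\sigma=1$, then $\m_0=0$ and $r=\frac12\dim M$. If $\sigma\ne1$, there are three cases.
\begin{enumerate}
\item[(a)] Two adjacent nodes $j,k$ are both moved by $\sigma$. This happens for $A_2$, for $A_n$ with $n\ge4$, for $E_6$, and for $\g=\mathfrak s\oplus\mathfrak s$ with $\mathfrak s$ of rank at least two. The vector $v=[e_j,e_k]$ has degree $2$. Either $\sigma v=-v$, or $\sigma v$ lies in another root space. So $0\neq v-\sigma v\in\m_2$.

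\item[(b)] $\g=D_n$ with $n\ge3$ (this includes $A_3$), and $\sigma$ exchanges the nodes $n-1$ and $n$. Suppose that $S$ contains another node, and let $k\le n-2$ be the largest one. Then the root $\alpha_k+\dots+\alpha_{n-1}$ has degree $2$ and is moved by $\sigma$, so $\m_2\ne0$.

If instead $S=\{n-1,n\}$, then in the standard realization $\sigma$ and $\exp(\pi i\ad\xi)$ are the conjugations by ${\rm diag}(1,\dots,1,-1)$ and ${\rm diag}(-1,\dots,-1,1,1)$. The product of these matrices has a one-dimensional $(+1)$-eigenspace. So $M$ is covered by $S^{2n-1}$.

\item[(c)] $\g=A_1\oplus A_1$, and $M$ is covered by $S^3$.
\end{enumerate}
Thus $\m_2\ne0$ whenever $\sigma\ne1$ and $M$ is not covered by an odd-dimensional sphere. In that situation
\[
r\ge\dim\m_1+\dim\m_2\ge\#(S/\sigma)+1 .
\]
The list above shows that $\#(S/\sigma)\ge2$ except for $A_2$, where $\dim M=5$. So, odd spheres apart, an irreducible $M$ has $r\geq1$, with $r=1$ only if $\dim M=2$ and $r=2$ only if $\dim M\le5$.

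For reducible $M$ all the data are direct sums over the factors. In particular, a reducible $M$ with $r=2$ and no odd-sphere factor has dimension four. We have proved the following.

\begin{theorem}\label{lie}
Suppose that no factor of $M$ is an odd-dimensional sphere. Then $\m_*$ generates the Lie algebra $\uu$. Moreover $r\ge2$ if $\dim M>2$, and $r\ge3$ if $\dim M\ge6$.
\end{theorem}

\section{Horizontal curves and minimal surfaces}

The construction in this Section is due to \cite{BG,EMQ,CP}. We derive the properties that we need from two published results. Let $\Lambda G$ be the group of smooth loops $S^1\to G$, with loop parameter $\lambda$. Let $\Lambda^+G$ consist of the loops that extend holomorphically to the disc, and let $\Omega U$ consist of the loops in $U$ that equal $1$ at $\lambda=1$.
\begin{itemize}
\item Multiplication $\Omega U\times\Lambda^+G\to\Lambda G$ is a diffeomorphism \cite[Ch.~8]{PS}.
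\item If a map $\Phi$ from a Riemann surface to $\Omega U$ satisfies $\Phi^{-1}\Phi_{,z}=(1-\lambda^{-1})A$ with $A$ independent of $\lambda$, then $\Phi|_{\lambda=-1}$ is harmonic \cite{Uh}.
\end{itemize}

Define $(\hat\sigma F)(\lambda)=\sigma F(-\lambda)\sigma$. Let $\mathcal G$ be the identity component of the fixed group of $\hat\sigma$ in $\Lambda^+G$. Put $\gamma(\lambda)=\lambda^{\ad\xi}$ and
\[
o=\gamma\,\Lambda^+G,\qquad Z=\mathcal G\cdot o\subset\Lambda G/\Lambda^+G .
\]
Loops that equal $1$ to high order at $\lambda=0$ act trivially on $Z$. Hence $Z$ is a finite-dimensional homogeneous complex manifold.

The Lie algebra of $\mathcal G$ is made of the pieces $\lambda^j\g_a^{\pm}$ with $j\ge0$, where the sign is $(-1)^j$. The isotropy algebra $\q$ of $o$ is made of the pieces with $j\ge a$. The remaining pieces form a nilpotent subalgebra $\n$, and we single out a subspace $\dd\subset\n$:
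\[
\n=\bigoplus_{0\le j<a}\lambda^j\g_a^{(-1)^j},\qquad
\dd=\bigoplus_{a>0}\lambda^{a-1}\m_a .
\]
The space $\q+\dd$ consists of the elements $y$ of the Lie algebra of $\mathcal G$ for which $\Ad(\gamma^{-1})y$ has at most a simple pole at $\lambda=0$. It is therefore invariant under the isotropy group, and defines an invariant holomorphic distribution $\cH\subset TZ$ of rank $r$.

\begin{definition}
A holomorphic curve in $Z$ is \emph{horizontal} if it is tangent to $\cH$.
\end{definition}

The group $N=\exp\n$ and its translates give charts on $Z$. In such a chart a horizontal curve is a map $n$ into $N$ with
\begin{equation}\label{weier}
n^{-1}dn=t,
\end{equation}
where $t$ is a holomorphic one-form with values in $\dd$. On a disc, $t$ and one value of $n$ can be chosen freely, and $n$ is then found by quadratures. If $\sigma=1$ and $S$ is the whole diagram, the $\lambda^0$ part of (\ref{weier}) is the equation of the curves behind (\ref{toda}).

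\medskip\noindent
Write a point of $Z$ as $\Phi\,\Lambda^+G$ with $\Phi\in\Omega U$, and define the smooth map
\[
\Pi(\Phi\,\Lambda^+G)=\Phi(-1)\,\sigma\in U\tau .
\]
Since $\hat\sigma\gamma=\gamma\,\gamma(-1)$, the involution $\hat\sigma$ fixes every point of $Z$. So $\hat\sigma\Phi=\Phi c$ for a constant $c\in U$. Evaluation at $\lambda=1$ and $\lambda=-1$ gives $(\Phi(-1)\sigma)^2=1$. Since $Z$ is connected and $\Pi(o)=\tau$, we obtain a map $\Pi:Z\to M_0$.

Let $\Gamma=F\cdot o$ be a horizontal curve, with $F$ locally holomorphic, and write
\[
F^{-1}F_{,z}\equiv\sum_{a>0}\lambda^{a-1}v_a\pmod{\q},\qquad v=\sum_{a>0}v_a .
\]
Then $(F\gamma)^{-1}(F\gamma)_{,z}$ has polar part $\lambda^{-1}v$. Factorize $F\gamma=\Phi b$ with $b\in\Lambda^+G$. The loop $\Phi^{-1}\Phi_{,\bar z}=-b_{,\bar z}b^{-1}$ has no negative powers of $\lambda$, and $\Phi^{-1}\Phi_{,z}$ has polar part $\lambda^{-1}\Ad(b(0))v$. These two loops are conjugate to each other and vanish at $\lambda=1$. Hence
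\[
\Phi^{-1}\Phi_{,z}=(1-\lambda^{-1})A,\qquad A=-\Ad(b(0))\,v .
\]

So $\Pi\circ\Gamma$ is harmonic. It is weakly conformal, because $A$ is nilpotent and therefore isotropic for the Killing form of each simple ideal. Its differential vanishes only where $v=0$. Every vector of $\cH$ is tangent to a horizontal curve, so $d\Pi$ is injective on $\cH$. At $o$ we may take $F=1$ and $b=1$, and then $A=-v$.

\begin{theorem}\label{twistor}
If $\Gamma$ is horizontal, then $\Pi\circ\Gamma$ is weakly conformal and harmonic. The differential $d\Pi$ is injective on $\cH$ at every point. After left translation to the identity, $d\Pi(\cH_o)=\m_*$.
\end{theorem}

\section{Principal curves and their deformations}

Put $e=\sum_ke_k$, where the sum is over all simple roots. Let $\rho\in\h$ be defined by $\alpha_k(\rho)=1$ for all $k$. The elements $e$ and $2\rho$ belong to a principal $\mathfrak{sl}_2$-triple in $\g^+$. The opposite Borel subalgebra of this triple lies in $\q$, and $e\in\q+\dd$. So the $SL_2$-orbit of $o$ is a horizontal rational curve
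\[
R:\CP^1\to Z,\qquad R(x)=\exp(xe)\cdot o .
\]
Since $S$ meets every factor, $\Pi\circ R$ is nonconstant in every factor of $M_0$.

\medskip\noindent
Let $X$ be a compact connected Riemann surface of genus $g$. Let $f:X\to\CP^1$ have degree $d>0$ and $c$ distinct critical points, and let $\nu_p$ be its local degree at $p$. Put
\[
\Gamma_0=R\circ f,\qquad \cV=\Gamma_0^*TZ .
\]
Let $\cS\subset\cV$ be the sheaf of first order deformations of $\Gamma_0$ that remain horizontal. Where $f$ is finite, write a deformation as $\exp(fe)\exp(\varepsilon y)\cdot o$, with $y$ a holomorphic function with values in $\n$. The operator $\ad e$ preserves $\n$, and $y$ is a section of $\cS$ exactly when
\begin{equation}\label{lin}
dy+[e,y]\,df\equiv0\pmod{\dd}.
\end{equation}
Near a pole of $f$ we translate by the Weyl element of $SL_2$. This gives the same equation with $-1/f$ in place of $f$. Note that $\cS$ is a sheaf of vector spaces, and in general not of $\mathcal O_X$-modules.

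\medskip\noindent
Decompose $\n=\n^1\oplus\dots\oplus\n^L$ by the eigenvalues of $\ad\rho$, which we call \emph{heights}. Here $L$ is the largest height of a root. The subspace $\dd$ is graded by height, and $\n^1\subset\dd$. We claim that for $l\ge2$ there is a linear map $\vartheta:\n^l\to\n^{l-1}$ with
\begin{equation}\label{inv}
[e,\vartheta v]\equiv v\pmod{\dd}.
\end{equation}
It is enough to treat $v=\lambda^jw$, where $w\in\g^\pm$ has height $l$ and all its components have degree greater than $j$. The space $\g^\pm$ is an $\mathfrak{sl}_2$-module and $l>0$. So $w=[e,u]$ for some $u\in\g^\pm$ of height $l-1$. Split $u=u_1+u_2$, where $u_1$ has degrees greater than $j$ and $u_2$ has degrees at most $j$. Since $e\in\g_0+\g_1$, the left side of
\[
w-[e,u_1]=[e,u_2]
\]
has degrees greater than $j$, and the right side has degrees at most $j+1$. Both sides therefore lie in $\g_{j+1}^\pm$, and $\vartheta v=\lambda^ju_1$ satisfies (\ref{inv}).

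\medskip\noindent
The Borel subgroup of $SL_2$ that fixes $o$ preserves the filtration of $T_oZ\cong\n$ by the subspaces of height at most $l$. This gives subbundles $\cV^l\subset\cV$ with
\[
\cV^l/\cV^{l-1}\cong\n^l\otimes f^*\mathcal O(2l).
\]
Fix an integer $\kappa\geq2$ and an effective divisor $D$ on $X$ with $\deg D\le\kappa$. Let $\cS(-D)$ consist of the sections of $\cS$ that vanish on $D$ as sections of $\cV$. Put
\[
\cS^l=\cS(-D)\cap\cV^l,\qquad W^l=\{w\in\n^l:[e,w]\in\dd\},\qquad E=\sum\nu_p\,p ,
\]
where the last sum is over the critical points of $f$ and the points in the support of $D$. We claim that
\begin{equation}\label{sandwich}
W^l\otimes f^*\mathcal O(2l)\bigl(-D-(l-1)E\bigr)\ \subset\ \cS^l/\cS^{l-1}\ \subset\ W^l\otimes f^*\mathcal O(2l).
\end{equation}

The second inclusion is the component of height $l+1$ of (\ref{lin}). For the first, take a germ $y_l$ of the sheaf on the left. Define successively
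\[
y_{j-1}=-\vartheta\Bigl(\frac{dy_j}{df}\Bigr),\qquad j=l,l-1,\dots,2 .
\]
At a point $p$ in the support of $E$, each of these $l-1$ steps lowers the order of vanishing by at most $\nu_p$. At any other point $df\neq0$. So all the $y_j$ are holomorphic and vanish on $D$.

The sum $y=y_1+\dots+y_l$ satisfies (\ref{lin}). In height $l+1$ this holds by the definition of $W^l$, in heights $2,\dots,l$ by (\ref{inv}), and in height $1$ because $\n^1\subset\dd$. This proves (\ref{sandwich}).

By the Riemann--Hurwitz formula, $\deg E\le 2d+2g-2+c+\kappa$. So the line bundle on the left of (\ref{sandwich}) has degree at least
\[
2ld-\kappa-(l-1)(2d+2g-2+c+\kappa)=2d-\kappa-(l-1)(2g-2+c+\kappa).
\]
This exceeds $2g-2$ for all $l\le L$ provided that
\begin{equation}\label{few}
2d>L(2g+c+\kappa).
\end{equation}
The sheaf on the left of (\ref{sandwich}) then has no first cohomology. It differs from $\cS^l/\cS^{l-1}$ only at finitely many points, so $H^1(X,\cS^l/\cS^{l-1})=0$ as well. Induction on $l$ gives
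\begin{equation}\label{vanish}
H^1(X,\cS(-D))=0\qquad\text{whenever }\deg D\le\kappa .
\end{equation}

\medskip\noindent
Condition (\ref{few}) can be met on every $X$. By the Riemann--Roch theorem there is a nonconstant meromorphic function $h$ of degree $\delta\le g+1$. Take
\[
f=h^{n}-{\rm const},
\]
with the constant chosen so that $0$ is a regular value of $f$. Every critical point of $f$ is a zero, a pole or a critical point of $h$. Hence
\[
c\le2\delta+(2\delta+2g-2)\le6g+2
\]
for all $n$. Choose the least $n$ for which $d=n\delta\ge L(4g+1+\kappa)$. Then (\ref{few}) holds, and
\begin{equation}\label{deg}
\kappa\le d\le L(4g+1+\kappa)+g+1 .
\end{equation}

\medskip\noindent
We now integrate the first order deformations. The holomorphic maps $X\to Z$ form a complex space \cite{Dou}. The condition that the differential take values in $\cH$ defines a closed complex subspace $\mathcal M$. Its Zariski tangent space at $\Gamma_0$ is $H^0(X,\cS)$.

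To show that $\mathcal M$ is smooth at $\Gamma_0$ we use the infinitesimal lifting criterion. Let $\mathcal A'\to\mathcal A$ be a surjection of local Artin $\mathbb C$-algebras whose kernel $I$ is annihilated by the maximal ideal. We must lift any horizontal deformation of $\Gamma_0$ over $\mathcal A$ to one over $\mathcal A'$.

On a small disc in $X$ the deformation is a solution of (\ref{weier}) with coefficients in $\mathcal A$. Lift the form $t$ and one value of $n$ to $\mathcal A'$, and integrate. This gives a horizontal lift on the disc.

On any open set, the lifts as maps form a torsor under $\cV\otimes I$. If one lift is horizontal, another is horizontal exactly when their difference satisfies (\ref{lin}). This is because $I$ is annihilated by the maximal ideal, so the equation for the difference is linear and involves only $\Gamma_0$. The obstruction to gluing the local horizontal lifts therefore lies in $H^1(X,\cS)\otimes I$, which vanishes by (\ref{vanish}) with $D=0$.

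So $\mathcal M$ is smooth at $\Gamma_0$. There is a holomorphic family $\Gamma_s$ of horizontal curves, with $s$ in a ball $B\subset H^0(X,\cS)$ about $0$, whose derivative at $s=0$ is the identity.

\medskip\noindent
Finally, (\ref{vanish}) says that any germs of $\cS$ at the points of $D$ agree along $D$ with a global section. We use two kinds of germs. The solutions of $dy+[e,y]\,df=0$ take arbitrary values at a given point. For $v\in\dd$, the solution of $dy+[e,y]\,df=v\,dz$ with $y(x)=0$ has derivative $v$ at $x$. Taking $D=x_1+\dots+x_\kappa$ and $D=2x$ gives the following result.

\begin{theorem}\label{deform}
Let $\kappa\ge2$. On every compact Riemann surface $X$ of genus $g$ there is a meromorphic function $f$, with regular value $0$ and degree $d$ satisfying {\rm(\ref{deg})}, such that $\Gamma_0=R\circ f$ belongs to a holomorphic family $\Gamma_s$, $s\in B$, of horizontal curves with the following properties.
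\begin{enumerate}
\item[{\rm(i)}] The first variations of the family at $s=0$ take arbitrary values at any $\kappa$ distinct points of $X$.
\item[{\rm(ii)}] For every $x\in X$ and $v\in\cH_{\Gamma_0(x)}$ there is a first variation $y$ with $y(x)=0$ and $y_{,z}(x)=v$.
\end{enumerate}
\end{theorem}

\section{Generic curves and minimal embeddings}

Suppose that no factor of $M$ is an odd-dimensional sphere and that $\dim M>2$. Apply Theorem \ref{deform} with $\kappa=2r+1$, and put
\[
\varphi_s=\Pi\circ\Gamma_s:X\to M_0\subset{\rm End}(\uu).
\]
By Theorem \ref{twistor} these maps are weakly conformal and harmonic. Energy is constant along a smooth family of harmonic maps, and it equals area for weakly conformal maps. Hence
\begin{equation}\label{area}
{\rm Area}(\varphi_s)=d\cdot{\rm Area}(\Pi\circ R).
\end{equation}
Shrink $B$ so that every $\varphi_s$ is nonconstant in each factor of $M_0$.

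\medskip\noindent
We first remove branch points and double points. Give $X$ a Riemannian metric. Let $\widehat X$ be the compact four-manifold with boundary obtained from $X\times X$ by replacing the diagonal with the unit tangent bundle. Let $\varrho$ be a function on $X\times X$ that is smooth and positive off the diagonal and equals the distance near it. The quotient
\[
\Delta(s,x,x')=\frac{\varphi_s(x')-\varphi_s(x)}{\varrho(x,x')}
\]
extends smoothly to $B\times\widehat X$. Its value at a unit tangent vector $u$ is $d\varphi_s(u)$. So $\varphi_s$ is an immersion if $\Delta(s,\cdot)$ has no zeros on $\partial\widehat X$, and an embedding if it has no zeros on $\widehat X$.

At $s=0$ the derivative $\partial_s\Delta$ has real rank at least $2r$ at every point of $\widehat X$. At an interior point $(x,x')$, use (i) to get variations that vanish at $x$ and take arbitrary horizontal values at $x'$. At a boundary point over $x$, use the variations in (ii). In both cases the image of $\partial_s\Delta$ contains $d\Pi$ of a fibre of $\cH$. By Theorem \ref{twistor} this space has real dimension $2r$.

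Since $\widehat X$ is compact, we may shrink $B$ so that the rank is at least $2r$ on all of $B\times\widehat X$. Locally, $2r$ suitable components of $\Delta$ then form a submersion in $s$. So the zeros of $\Delta$ on the boundary and in the interior lie in countably many submanifolds of real dimensions
\[
\dim_{\mathbb R} B+3-2r\qquad\text{and}\qquad\dim_{\mathbb R} B+4-2r
\]
respectively. A manifold of dimension less than $\dim_{\mathbb R}B$ projects to a null set in $B$. By Theorem \ref{lie}, $\varphi_s$ is therefore an immersion for almost every $s\in B$. If $\dim M\ge6$, it is an embedding for almost every $s$.

\medskip\noindent
Next we show that $\varphi_s$ is full for all $s$ in a nonempty open subset of $B$. Since $d\ge2r+1$, there are distinct points $x_0,\dots,x_{2r}$ in $f^{-1}(0)$. The curve $\Gamma_0$ sends all of them to $o$. For small $s$ put
\[
w_j(s)=\log\bigl(\varphi_s(x_0)^{-1}\varphi_s(x_j)\bigr)\in\uu,\qquad j=1,\dots,2r .
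\]
By (i) there is a first variation $s_1$ that vanishes at $x_0$ and whose values at $x_1,\dots,x_{2r}$ form a real basis of $\cH_o$. By Theorem \ref{twistor},
\[
w_j(\varepsilon s_1)=\varepsilon u_j+O(\varepsilon^2),
\]
where the $u_j$ form a basis of $\m_*$. They generate $\uu$ by Theorem \ref{lie}, and generating $\uu$ is an open condition. Fix a small real $\varepsilon\neq0$. Then the $w_j(s)$ generate $\uu$ for all $s$ near $\varepsilon s_1$.

Take such an $s$, and suppose that $\varphi_s(X)$ lies in a connected totally geodesic submanifold $M'$ of $M_0$. We may assume that $M'$ is complete. Its tangent space at $p=\varphi_s(x_0)$ is a Lie triple system $\m'$. The subalgebra $\uu'=\m'+[\m',\m']$ is stable under the involution $p$, and $\m'$ is the $(-1)$-eigenspace of $p$ on $\uu'$.

Every point of $M'$ has the form $upu^{-1}$ with $u\in\exp\m'$. As an automorphism of $\uu$, it therefore preserves $\uu'$. So each $\varphi_s(x_0)^{-1}\varphi_s(x_j)$ preserves $\uu'$. These automorphisms are close to the identity, so their logarithms $\ad w_j(s)$ preserve $\uu'$ too. Hence $\uu'$ is an ideal of $\uu$.

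Being a $p$-stable ideal, $\uu'$ is the sum of the Lie algebras of some of the factors. If a factor were missing, $\varphi_s$ would be constant in that factor, which we have excluded. Thus $\uu'=\uu$ and $M'=M_0$.

\medskip\noindent
A nonempty open set is not a null set. So we can choose $s$ such that $\varphi_s$ is a full immersion, and an embedding if $\dim M\ge6$. The map $\varphi_s$ is homotopic to $\varphi_0$, which factors through $\CP^1$. It therefore lifts to the covering space $M$. The lift is conformal, minimal and full, has the same area, and is an embedding whenever $\varphi_s$ is.

\medskip\noindent
For the converse, suppose that $S^{2m+1}$ is a factor of $M$. A conformal minimal immersion of $\CP^1$ in $M$ lifts to the universal cover. Its projection to $S^{2m+1}$ is a harmonic two-sphere. By Calabi's theorem \cite{Cal,EW}, such a map lies in a great subsphere of even dimension. So the immersion is not full. Together with (\ref{deg}) and (\ref{area}), this proves our main result.

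\begin{theorem}\label{main}
Let $M$ be a Riemannian symmetric space of compact type with $\dim M>2$. The following are equivalent.
\begin{enumerate}
\item[{\rm(1)}] Every compact Riemann surface has a full conformal minimal immersion in $M$.
\item[{\rm(2)}] The Riemann sphere has a full conformal minimal immersion in $M$.
\item[{\rm(3)}] No factor of $M$ is an odd-dimensional sphere.
\end{enumerate}
If these conditions hold and $\dim M\ge6$, then every compact Riemann surface has a full conformal minimal embedding in $M$. In genus $g$, the immersion or embedding can be chosen with area at most
\[
\bigl((4L+1)g+2L(r+1)+1\bigr)\cdot{\rm Area}(\Pi\circ R),
\]
where $L$, $r$ and $R$ depend only on $M$.
\end{theorem}

\section{Minimal embeddings and classical Toda systems}

The embedding statement fails for $S^4$. An embedded two-sphere in $S^4$ has trivial normal bundle, and a minimal two-sphere in $S^4$ with trivial normal bundle is totally geodesic \cite{Ru}.

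\medskip\noindent
The linear growth of the area is optimal, even among all conformal minimal immersions. Embed $M$ isometrically in a Euclidean space. The Euclidean mean curvature $H$ of a minimal surface of $M$ is then bounded by a constant $C$ that depends only on this embedding.

Let $X$ be a hyperbolic surface of genus $g$ with first eigenvalue $\lambda_1$, and let $\varphi:X\to M$ be a conformal minimal immersion. The inequalities of Li and Yau \cite[Theorem 1 and Lemma 1]{LY} give
\[
4\pi(g-1)\lambda_1\le2\int_X|H|^2\,dA_\varphi\le2C^2\,{\rm Area}(\varphi).
\]
In every sufficiently large genus there are hyperbolic surfaces with $\lambda_1$ greater than a fixed positive constant \cite{Mi}. On these surfaces every conformal minimal immersion in $M$ has area at least a fixed positive multiple of $g$.

\medskip\noindent
When $\sigma=1$, the set $S$ may be prescribed, and it determines $M_0$. In the following three cases $\g_a=0$ for $a>2$. Then $Z$ is a flag manifold and we recover the surfaces of \cite{Do}, whose notation $E_k$ for the Frenet vectors we keep.

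For $A_n$ with $n\ge3$, take $S=\{k-1,k\}$ with $2\le k\le n$. Then $M_0=\CP^n$. By \cite{EW}, a full map $\Pi\circ\Gamma$ is the Frenet vector $E_k$ of a nondegenerate holomorphic curve. So for each such $k$, every compact Riemann surface carries a curve in $\CP^n$ for which $E_k$ is a minimal embedding.

For $B_m$ with $m\ge3$, take $S=\{m\}$. Then $Z=SO(2m+1)/U(m)$ and $M_0=\mathbb{RP}^{2m}$. By \cite{Cal,EW}, a full map $\Pi\circ\Gamma$ is the middle Frenet vector $E_{m+1}$ of a maximally isotropic curve. So every compact Riemann surface carries such a curve, and with it a solution of the $B_m$-Toda system away from finitely many points, for which $E_{m+1}$ is an embedding in $\mathbb{RP}^{2m}$. This embedding lifts to $S^{2m}$.

For $C_m$ with $m\ge3$, take $S=\{1\}$. Then $\Pi$ is the Penrose fibration $\CP^{2m-1}\to\mathbb{HP}^{m-1}$. Every compact Riemann surface is a horizontal curve in $\CP^{2m-1}$ whose projection is a full minimal embedding.

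\section{Conclusion}

Horizontal holomorphic curves give full minimal surfaces of every compact conformal type in every symmetric space of compact type that has dimension greater than two and no odd-sphere factor. From dimension six on, these surfaces can be embedded. The proof is uniform in the Lie type. It covers inner spaces, outer spaces and Lie groups together, and the odd spheres appear as the only factors for which $\m_*$ fails to generate $\uu$.

\medskip\noindent
The curves are obtained from an existence theorem and not from closed formulae. Two questions remain. We do not know whether every compact Riemann surface has a full conformal minimal embedding in $\CP^2$, $S^2\times S^2$ or $SU(3)/SO(3)$, where our method gives immersions. Nor does the method say which conformal types of positive genus occur as full minimal surfaces in odd-dimensional spheres.

\end{document}
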